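\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\DD}{\mathbb D}
\newcommand{\sB}{\mathcal B}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sG}{\mathcal G}
\newcommand{\sH}{\mathcal H}
\newcommand{\sK}{\mathcal K}
\newcommand{\sM}{\mathcal M}
\newcommand{\sQ}{\mathcal Q}
\newcommand{\sX}{\mathcal X}
\newcommand{\sY}{\mathcal Y}
\newcommand{\KK}{\mathbf K}
\newcommand{\Ga}{\Gamma}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Cut}{Cut}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

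\title[Stable homology of centralizers]
{Stable homology of centralizers of finite subgroups of $\Out(F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Galatius proved that the automorphism groups of free groups have the same
stable homology as the symmetric groups. We prove the equivariant form of
this theorem, for all actions of a finite group $G$ on a finite graph.

When the strata of the action have large genus, a canonical finite index
subgroup of the centralizer of $G$ in $\Out(F_n)$ has the integral homology
of a product of free infinite loop spaces, one for each stratum, in an
explicit range. When $G$ permutes a basis of the free group, the range does
not depend on $G$, and $G$ may be infinite.
\end{abstract}

\maketitle

\section{Introduction}

In this article we determine, in a stable range, the homology of the
centralizers of the finite subgroups of $\Out(F_n)$. These centralizers are
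the orbifold fundamental groups of the moduli spaces of graphs with a given
symmetry.

For the trivial subgroup the answer is known. The homology of $\Aut(F_n)$
and of $\Out(F_n)$ stabilizes to a common value \cite{HV,HVW}, which was
found in \cite{Ga}. Write $Q_0(Y)$ for the base component of
$\Omega^\infty\Sigma^\infty Y$.

\begin{theo}[Galatius]\label{galatius}
The inclusions of the symmetric groups $\Sigma_n\subset\Aut(F_n)$ induce an
isomorphism in integral homology in the limit $n\to\infty$. The limit is
$H_*(Q_0(S^0))$.
\end{theo}

Let now $G\subset\Out(F_n)$ be finite, $n\geq2$. Then $G$ is realized by an
action on a finite connected graph $X$ with fundamental group $F_n$
\cite{Cu}, and we subdivide $X$ so that no edge is inverted. The centralizer
of $G$ is the group $\sE_G(X)$ of $G$-homotopy classes of $G$-homotopy
equivalences of $X$ (Remark \ref{centralizer}). Krsti\'c and Vogtmann
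\cite{KV} constructed its Outer space and deduced its finiteness properties.
We denote by
\[
\sE^0_G(X)\subset\sE_G(X)
\]
the finite index subgroup which preserves each component of each fixed set
$X^H$, $H\leq G$.

The role of the rank $n$ is taken by several numbers. Let $C$ be a component
of $X^H$. Let $Z\subset C$ be the set of points whose stabilizer is larger
than $H$, and let $W$ be the stabilizer of $C$ in $N_G(H)/H$. Then $W$ acts
freely on $C\setminus Z$. A \emph{stratum} is a conjugacy class $c$ of pairs
$(H,C)$; its \emph{group} and its \emph{genus} are
\[
W_c:=W,\qquad n_c:=b_1(C/W)-b_1(Z/W).
\]
The stratum is \emph{trivial} if $C$ is contractible, or if $Z\subset C$ is
a homotopy equivalence. Attaching an orbit of loops $G/H\times S^1$ along
the orbit of a vertex of $C$ raises $n_c$ by one, and does not change the
other genera. So every action can be stabilized until all its genera are
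large.

Let $\ell(W)\leq\log_2|W|$ be the maximal length of a chain of subgroups of
$W$. Our main result is the following.

\begin{theo}\label{main}
Let $G$ be a finite group and $X$ a finite $G$-graph. Assume that
$n_c\geq 2k+2\ell(W_c)+2$ for every nontrivial stratum $c$. Then
\[
H_i(\sE^0_G(X),\ZZ)\cong
H_i\Big(\prod_{c\ \mathrm{nontrivial}}Q_0\big((BW_c)_+\big),\ZZ\Big)
\qquad\text{for } i\leq k .
\]
In particular $H_i(\sE_G(X),\QQ)=0$ for $0<i\leq k$.
\end{theo}

For instance, let $G=\ZZ/p$ act on a connected graph. Suppose that the free
stratum has large genus, and that the fixed set consists of $a$ graphs of
large rank and of any number of points. Then the stable homology is that of
$Q_0((B\ZZ/p)_+)\times Q_0(S^0)^a$.

For permutation actions one can say more. Let $G$ be any group, acting on a
group $P$ and on a set $S$, and let $F(S)$ be the free group on $S$. Let
$\Aut_G(P;S)$ be the group of $G$-equivariant automorphisms of $P*F(S)$
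which are the identity on $P$. It contains the group $\Aut_G(S)$ of
equivariant permutations of $S$.

\begin{theo}\label{perm}
Assume that $S$ has finite stabilizers and finitely many orbits, and that
each orbit type which occurs in $S$ occurs at least $2k+2$ times. Then the
inclusion $\Aut_G(S)\subset\Aut_G(P;S)$ induces an isomorphism on
$H_i(-,\ZZ)$ for $i\leq k$.
\end{theo}

For $P=1$ and $G\subset\Sigma_n$, this says that the centralizers of $G$ in
$\Sigma_n$ and in $\Aut(F_n)$ have the same homology in this range. If all
orbit types occur, it is the homology of a component of the fixed point
space of the $G$-sphere spectrum, by the tom Dieck splitting \cite{tD}. The
case of free $G$-sets shows that the non-abelian assembly map of Bohmann and
Szymik \cite{BS} is an equivalence for every group (Corollary
\ref{assembly}).

Both theorems follow from a result about a single stratum. Let
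$f\colon A\to W$ be a homomorphism, and let $\lambda$ be the maximal length
of a chain of subgroups from $f(A)$ to $W$. Extend $f$ to a surjection
$\varphi\colon A*F_n\to W$, and let $\Ga_n(f)$ be the group of automorphisms
of $A*F_n$ which fix $A$ pointwise and preserve $\varphi$. In Subsection
\ref{groupoids} we define $\Ga_n(f)$ more generally for a family of $r$
groups mapping to $W$.

\begin{theo}\label{technical}
If $\lambda<\infty$ and $n\geq 2k+2\lambda+2$, the natural homomorphisms
\[
\Ga_n(f)\longrightarrow\Ga_{n+r-1}(\mathrm{id}_W)\longleftarrow
W\wr\Sigma_{n+r-1}
\]
induce isomorphisms on $H_i(-,\ZZ)$ for $i\leq k$, and these homology groups
are those of $Q_0(BW_+)$.
\end{theo}

The closest earlier work is due to Randal-Williams \cite{RW}, who considers
graphs with a map to a background space $B$. He sketches how Galatius'
argument gives the limit $Q_0(B_+)$ for connected $B$, and he proves
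stability for simply connected $B$. The choice $B=BG$ corresponds to free
actions. For $W=1$, Hatcher and Wahl \cite{HW1,HW} proved stability for
several families of relative automorphism groups which come from
$3$-manifolds. For manifolds with a finite group action, the cobordism
category was determined by Galatius and Sz\H ucs \cite{GS}. To our
knowledge, neither the limit in Theorem \ref{main} for non-free actions, nor
a stable range for $G\neq1$, was known. We do not claim that our ranges are
optimal.

Let us indicate where the methods come from. Our complex of handles is an
algebraic version of a complex of \cite{HW}, and we adapt their argument on
join complexes. The connectivity input comes from Outer space
\cite{CV,GL}, in the manner of Br\"uck and Gupta \cite{BG}. To identify the
limit we do not use scanning. We reduce to Theorem \ref{galatius} by a
d\'evissage in a $Q$-construction for graphs, modelled on Quillen's
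``$+=Q$'' theorem \cite{Gr} and on Tillmann's argument \cite{Ti}. Related
categories of graphs attached to spaces appear in \cite{BZ}.

Section 2 introduces the groups $\Ga_n(f)$ and their classifying spaces.
Section 3 proves homological stability, and Section 4 computes the limit and
proves Theorem \ref{technical}. Sections 5 and 6 contain the proofs of
Theorems \ref{perm} and \ref{main}.

\subsection{Notation}
Homology has integer coefficients. A space is \emph{$d$-acyclic} if its
reduced homology vanishes in degrees $\leq d$. A map is a
\emph{$k$-isomorphism} if it induces isomorphisms on $H_i$ for $i\leq k$.

We write $|\sC|$ for the classifying space of a category. The classifying
space of a Grothendieck construction is the corresponding homotopy colimit
\cite{Th}. If $\sC$ is symmetric monoidal, $\KK(\sC)$ is its connective
spectrum \cite{Se} and $\sC^{gp}:=\Omega^\infty\KK(\sC)$. We use three
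standard facts.
\begin{itemize}
\item[(F1)] $H_*(\sC^{gp})=H_*(|\sC|)[\pi_0^{-1}]$, see \cite{MS}.
\item[(F2)] If a diagram of spaces $\Phi$ on $\sC$ sends every morphism to a
homology equivalence, then $\Phi(x)$ maps by a homology equivalence to the
homotopy fibre of $\hocolim\Phi\to|\sC|$ over $x$, see \cite{MS,Ti}.
\item[(F3)] A map of group extensions which is the identity on the quotients
and a $k$-isomorphism on the kernels is a $k$-isomorphism. This follows by
comparing the Hochschild--Serre spectral sequences.
\end{itemize}

\section{Free groupoids and labelled graphs}

\subsection{The groups $\Ga_n(f)$}\label{groupoids}
We regard groups as groupoids with one object. Let
$\sY=A_1\sqcup\dots\sqcup A_r$, $r\geq1$, with objects $y_1,\dots,y_r$, and
let $f\colon\sY\to W$ be a functor to a group. We assume that the maximal
length $\lambda$ of a chain of subgroups from $f(A_1)$ to $W$ is finite.
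Thus $\lambda=0$ if $f(A_1)=W$, and $\lambda\leq\ell(W)$ if $W$ is finite.
For a finite set $S$, we write $f\sqcup S$ for the result of adding to $\sY$
the elements of $S$, as objects with trivial group.

\begin{defin}
A \emph{free $f$-groupoid} is a groupoid
$\FF=\sY*\langle x_1,\dots,x_e\rangle$, obtained by freely adjoining
finitely many arrows between objects of $\sY$, together with a functor
$\varphi\colon\FF\to W$ extending $f$. The basis $(x_j)$ is not part of the
structure. Isomorphisms are the identity on $\sY$ and preserve $\varphi$.

We call $\FF$ \emph{admissible} if it is connected and $\varphi$ maps its
vertex groups onto $W$. Its \emph{genus} is then $n=e-r+1$.
\end{defin}

The next lemma uses an argument of Gilman \cite{Gi}.

\begin{lemma}\label{unique}
For $n\geq2\lambda$ there is, up to isomorphism, exactly one admissible
$f$-groupoid of genus $n$.
\end{lemma}

\begin{proof}
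Fix $w_1,\dots,w_\lambda$ which generate $W$ together with $f(A_1)$. Using
them as values of $\varphi$ on loops gives existence.

Given $\FF$, choose a basis made of loops $x_1,\dots,x_n$ at $y_1$ and of
arrows $t_i\colon y_1\to y_i$, $i\geq2$. Let $W'$ be generated by $f(A_1)$
and the $\varphi(x_j)$. If $W'\neq W$, then fewer than $\lambda$ of the loops
are needed to generate $W'$, so some $x_j$ is redundant. Multiplying it by a
suitable $t_iat_i^{-1}$, $a\in A_i$, enlarges $W'$. Hence we may assume that
$W'=W$, and then $\lambda$ of the loops suffice.

Multiplying by words in these loops and in $A_1$, we give $\lambda$ other
loops the values $w_1,\dots,w_\lambda$. Using the latter in the same way, we
give all remaining basis elements the value $1$.
\end{proof}

For $n\geq2\lambda$, let $\Ga_n(f)$ be the automorphism group of this
groupoid. Pushing out along $f$ defines the homomorphism
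$\Ga_n(f)\to\Ga_{n+r-1}(\mathrm{id}_W)$. The group $W\wr\Sigma_n$ embeds in
$\Ga_n(\mathrm{id}_W)$: it permutes a basis contained in $\ker\varphi$, and
conjugates its elements by elements of $W$.

\subsection{Categories of graphs}
A \emph{graph} consists of finite sets of vertices and half-edges, a map
attaching each half-edge to a vertex, and an involution of the half-edges.
The free orbits of the involution are the \emph{edges}, and its fixed points
are the \emph{legs}. A subgraph consists of vertices and edges. Unless we
say otherwise, a graph $\Theta$ is connected, it has a base vertex $*$, and
all other vertices have valence at least three, counting legs.

Let $U\ni*$ be a connected subgraph of $\Theta$. The \emph{restriction}
$\Theta|U$ has the vertices and edges of $U$; all other half-edges of
$\Theta$ at these vertices are kept as legs.

\begin{defin}
The objects of $\sQ$ are the graphs. A morphism $\Theta\to\Theta'$ consists
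of
\begin{itemize}
\item a connected subgraph $U\ni*$;
\item a subgraph $K\subset U$ with the same vertices, whose components are
trees, except possibly the component $K_0$ of $*$;
\item a based isomorphism of $\Theta'$ with the graph $(\Theta|U)/K$, in
which each component of $K$ is collapsed to a vertex.
\end{itemize}
Composition is defined by taking preimages. The subcategory $\sX\subset\sQ$
has the same objects, and the morphisms for which $K_0$ is a tree too. A
morphism of $\sX$ with $U=\Theta$ is a \emph{forest collapse}.
\end{defin}

Let $\Pi(\Theta)$ be the fundamental groupoid of the space
$\Theta\setminus\{*\}$, with one object in the interior of each half-edge. A
morphism $\Theta\to\Theta'$ induces a functor $\Pi(\Theta')\to\Pi(\Theta)$,
which is injective on objects.

Let $f\colon\sY\to\sB$ be any functor of groupoids. A \emph{$\sB$-label} of
$\Theta$ is a functor $\xi\colon\Pi(\Theta)\to\sB$. An \emph{$f$-label}
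consists of $\xi$ and, for each half-edge $h$ at $*$, of an object $y_h$ of
$\sY$ and an arrow $\theta_h\colon f(y_h)\to\xi(h)$. Labels form groupoids;
an isomorphism of $f$-labels is a natural isomorphism of the functors $\xi$
together with compatible arrows between the objects $y_h$.

The $\sB$-labels are a covariant functor on $\sQ$, and the $f$-labels are a
covariant functor on $\sX$. Indeed, let $h'$ be a half-edge at the base of
$\Theta'$. In $\Theta$ it is attached to the tree $K_0$, and the path from
$*$ to $h'$ through $K_0$ begins with a half-edge $h$. We set $y_{h'}=y_h$,
and we compose $\theta_h$ with the value of $\xi$ on this path.

We denote the Grothendieck constructions by $\sQ_\sB$ and $\sX_f$. Let
$\sG_f\subset\sX_f$ consist of the graphs without legs and of the forest
collapses. These three categories are symmetric monoidal under the wedge sum
$\vee$. They are functorial in $f$, and invariant under equivalences of
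groupoids.

\subsection{Outer space}
Let $f$ be again as in Subsection \ref{groupoids}. For a finite set $S$, let
$\sG_f(S)$ be the category of $f$-labelled graphs with set of legs $S$. Its
morphisms are the forest collapses, with isomorphisms of labels which are
the identity at the legs.

For $\Theta\in\sG_f(S)$, let $\Theta^\natural$ be the graph of groups
obtained by replacing $*$ with vertices $y_1,\dots,y_r$, carrying the groups
$A_i$, and attaching each half-edge $h$ at $*$ to $y_h$. Its fundamental
groupoid, based at the $y_i$ and at the legs, is a free
$(f\sqcup S)$-groupoid $\FF(\Theta)$, where $\varphi$ is given by $f$, $\xi$
and the $\theta_h$. Morphisms induce isomorphisms of these groupoids. A
\emph{marking} of $\Theta$ by $\FF$ is an isomorphism $\FF(\Theta)\cong\FF$.

\begin{prop}\label{spine}
Let $\FF$ be a connected free $(f\sqcup S)$-groupoid. The category of
objects of $\sG_f(S)$ marked by $\FF$ is contractible. Hence the
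corresponding component of $|\sG_f(S)|$ is a classifying space for
$\Aut(\FF)$.
\end{prop}

\begin{proof}
The two assertions are equivalent by Quillen's Theorem B \cite{Qu}. The
functor $\varphi$ determines $\xi$ and the $\theta_h$ up to a unique
isomorphism, so we may assume that $W=1$.

Suppose first that $S=\emptyset$, and that the $A_i$ are nontrivial and
finitely generated. Consider the minimal actions of $A_1*\dots*A_r*F_n$ on
trees, with trivial edge stabilizers, whose nontrivial vertex stabilizers
are the conjugates of the $A_i$. By Bass--Serre theory, the category of
marked graphs is equivalent to the poset of these trees, ordered by
collapse. This poset is the spine of a restricted deformation space of a
finitely generated group. All such spaces are contractible in the weak
topology, by \cite[Section 6]{GL}.

For $S=\emptyset$ the second assertion says that a map which is natural in
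the $A_i$ is an equivalence. It therefore passes to filtered colimits and to
retracts. Every group $A$ is a retract of $A\times\ZZ$, which is a filtered
union of nontrivial finitely generated groups. This settles the case
$S=\emptyset$.

In general, cap each leg $s$ with a vertex $s$. This identifies our category
with the full subcategory of marked objects of $\sG_{f\sqcup S}$ in which
the vertices $s$ of $\Theta^\natural$ are univalent. The inclusion has a
right adjoint: if $s$ has valence at least two, make it an ordinary vertex,
and join it by an edge to a new vertex $s$. So the inclusion is a homotopy
equivalence.
\end{proof}

\section{Simplicial complexes and spectral sequences}

In the first two subsections $\FF$ is an admissible $f$-groupoid of any
genus $n$, and $N:=n-\lambda$.

\subsection{The complex of cut systems}

\begin{lemma}\label{normalform}
If $\DD$ is connected and $\DD*\langle x\rangle=\DD*\langle z\rangle$, then
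$x=dz^{\pm1}d'$ with $d,d'\in\DD$.
\end{lemma}

\begin{proof}
Multiplying by arrows of $\DD$, we reduce to the case of groups, and we may
assume that the reduced word of $x$ begins and ends with $z^{\pm1}$. Let it
contain $m$ letters $z^{\pm1}$. Since $x$ has infinite order, each $x^j$,
$j\neq0$, also begins and ends with such a letter, and contains at least $m$
of them. So no cancellation occurs in an alternating product of powers of
$x$ and nontrivial elements of $\DD$. Since $z$ is such a product, $m=1$.
\end{proof}

\begin{defin}
A \emph{cut system} is a set $\sigma=\{\DD_0,\dots,\DD_p\}$ of subgroupoids
for which there is a decomposition $\FF=\DD*\langle z_0,\dots,z_p\rangle$,
with $\DD$ an admissible $f$-groupoid and
$\DD_j=\DD*\langle z_i:i\neq j\rangle$. Cut systems are the simplices of a
simplicial complex $\Cut(\FF)$.
\end{defin}

Note that $\DD=\bigcap_j\DD_j$. We call an arrow $x$ \emph{dual to $\DD_j$
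in $\sigma$} if $\FF=\DD_j*\langle x\rangle$ and $x\in\DD_i$ for all
$i\neq j$. By Lemma \ref{normalform} and the uniqueness of reduced words,
these are exactly the arrows in $\DD z_j^{\pm1}\DD$. Hence any choice of one
dual arrow for each $j$ can serve as $z_0,\dots,z_p$.

For the next lemma, let $\Lambda$ be a finite connected graph with arbitrary
valences. Suppose that a subgroup $W_v\leq W$ is given at each vertex, and
an element of $W$ on each oriented edge. A subgraph containing all vertices
is \emph{full} if it is connected, and if the values of its cycles and the
transported groups $W_v$ generate $W$. For $\Lambda$ full, let $I(\Lambda)$
be the simplicial complex of the sets $E$ of edges such that
$\Lambda\setminus E$ is full.

\begin{lemma}\label{visible}
Assume that, for some vertex $v$, all chains of subgroups from $W_v$ to $W$
have length at most $\lambda$. Then $I(\Lambda)$ is
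$(b_1(\Lambda)-\lambda-2)$-acyclic.
\end{lemma}

\begin{proof}
We use induction on the number of edges, and put $d=b_1(\Lambda)-\lambda-2$.
We choose an edge $e$, and let $I'\subset I(\Lambda)$ consist of the sets
not containing $e$.

If possible, take for $e$ an edge which is not a loop. Then
$I'=I(\Lambda/e)$, where the merged vertex carries the group generated by
the two transported groups. Otherwise $\Lambda$ is a rose. If $W_v=W$, then
$I(\Lambda)$ is the full simplex on the loops, and we are done. If not, take
a loop $e$ whose value $w$ is not in $W_v$. Then $I'$ is the complex of the
rose without $e$, with vertex group $\langle W_v,w\rangle$, and both $b_1$
and $\lambda$ drop by one. In both cases $I'$ is $d$-acyclic.

If $\Lambda\setminus e$ is not full, then $I(\Lambda)=I'$. Otherwise
$I(\Lambda)$ is obtained from $I'$ by coning off $I(\Lambda\setminus e)$,
which is $(d-1)$-acyclic.
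\end{proof}

\begin{prop}\label{cut}
1. The link in $\Cut(\FF)$ of a simplex $\sigma$ with $j\geq0$ vertices is
$(N-j-2)$-acyclic.

2. For $a\geq1$, the poset $P_a(\FF)$ of simplices with at least $a$
vertices is $(N-a-1)$-acyclic.
\end{prop}

\begin{proof}
1. Let $\Theta\in\sG_f$ be marked by $\FF$. A simplex $E$ of
$I(\Theta^\natural)$ defines a cut system, formed by the groupoids of the
graphs $\Theta^\natural\setminus e$, $e\in E$. Let $\sK_\sigma$ be the
category of pairs $(\Theta,E)$ which define $\sigma$; its morphisms preserve
$E$ and collapse no edge of $E$.

We claim that $\sK_\sigma$ is contractible. Fix dual arrows $z_i$ for
$\sigma$. By the description of dual arrows, in any object $(\Theta,E)$ the
arrow $z_i$ crosses the $i$-th edge of $E$ once, and no other edge of $E$.
Cutting the edges of $E$ splits $z_i$, in a unique way, into two arrows
$u_i,v_i$ ending at the new legs. The cut graph is thus marked by
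$\DD*\langle u_i,v_i\rangle_i$, a groupoid with $2j$ new objects. Gluing the
legs is the inverse operation, so the claim follows from Proposition
\ref{spine}.

The complexes $I(\Theta^\natural\setminus E)$ form a contravariant diagram
on $\sK_\sigma$, which maps to the link of $\sigma$. Order the vertices of
$\Cut(\FF)$, so that these become maps of semi-simplicial sets. In each
degree, the part of the homotopy colimit which lies over a simplex $\tau$ of
the link is $|\sK_{\sigma\cup\tau}|$, hence contractible. Therefore the link
is equivalent to $\hocolim I(\Theta^\natural\setminus E)$. By Lemma
\ref{visible}, this is a homotopy colimit of $(N-j-2)$-acyclic spaces over a
contractible category.

2. The case $a=1$ is part 1 for $\sigma=\emptyset$. One obtains $P_a$ from
$P_{a+1}$ by coning off the links of the simplices with $a$ vertices. So
$H_i(P_a,P_{a+1})=0$ for $i\leq N-a-1$, and we conclude by induction on $a$.
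\end{proof}

\subsection{The complex of handles}
Fix objects $y,y'$ of $\sY$ and an element $w\in W$. A \emph{handle} is an
arrow $x\colon y\to y'$ with $\varphi(x)=w$. Freely adjoining a handle
defines a \emph{stabilization homomorphism} $\Ga_n(f)\to\Ga_{n+1}(f)$.

Let $\sH(\FF)$ be the following semi-simplicial set. A $p$-simplex is a
decomposition $\FF=\DD*\langle x_0,\dots,x_p\rangle$, with $\DD$ admissible
and $(x_j)$ an ordered list of handles. The $j$-th face moves $x_j$ into
$\DD$.

\begin{prop}\label{handles}
$\sH(\FF)$ is $\lfloor(N-3)/2\rfloor$-acyclic.
\end{prop}

\begin{proof}
We may assume $N\geq1$. Let $a=\lceil N/2\rceil$. A simplex $\alpha$ of
$\sH(\FF)$ is \emph{compatible} with $\sigma\in P_a(\FF)$ if its cut system
is contained in $\sigma$, and each $x_j$ is dual in $\sigma$ to the
corresponding vertex. Let $T$ be the bi-semi-simplicial set of pairs
$(\alpha,\sigma_0\subset\dots\subset\sigma_q)$ with $\alpha$ compatible with
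every $\sigma_i$.

Fix the chain. Then $\alpha$ is an injective word in the vertices of
$\sigma_0$, in which each letter is decorated by a handle dual to it in
$\sigma_q$. Such handles exist, because the intersection of $\sigma_q$ is
admissible. These words are the ordered simplices of a join of at least $a$
nonempty sets, so they form an $(a-2)$-connected space
\cite[Proposition 2.14]{RWW}. Hence $T\to P_a(\FF)$ is an
$(a-2)$-isomorphism.

Fix instead $\alpha=(\DD;x_0,\dots,x_p)$. Intersecting the additional
vertices with $\DD$ identifies the compatible $\sigma$ with the cut systems
of $\DD$, possibly empty, which have at least $a-p-1$ vertices. If
$a\leq p+1$, this poset has a least element. Otherwise it is
$(N-a-1)$-acyclic by Proposition \ref{cut}, since $\DD$ has genus $n-p-1$.
Hence $T\to\sH(\FF)$ is an $(N-a-1)$-isomorphism.

As $P_a(\FF)$ is $(N-a-1)$-acyclic, $\sH(\FF)$ is
$\min(a-2,N-a-1)$-acyclic. This is the assertion.
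\end{proof}

\subsection{The spectral sequences}

\begin{theo}\label{stability}
For every choice of $(y,y',w)$, the map $H_k(\Ga_n(f))\to H_k(\Ga_{n+1}(f))$
is surjective for $n\geq2k+2\lambda$, and bijective for
$n\geq2k+2\lambda+2$.
\end{theo}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. Put $m=n-2\lambda$,
and let $\Ga_{n+1}(f)$ act on $\sH(\FF)$, where $\FF$ has genus $n+1$. For
$p\leq m$ the action on $p$-simplices is transitive by Lemma \ref{unique},
with stabilizer $\Ga_{n-p}(f)$. The augmented spectral sequence of the
action therefore has
\[
E^1_{p,q}=H_q(\Ga_{n-p}(f)),\qquad -1\leq p\leq m .
\]
By Proposition \ref{handles}, $E^\infty_{p,q}=0$ for $p+q\leq(m-2)/2$.

The faces of a simplex differ by permutations of its handles, and these
commute with its stabilizer. So $d^1$ is zero on $E^1_{p,q}$ for odd $p$,
and is the stabilization map for even $p$. By induction, for $q<k$ we have
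$E^2_{p,q}=0$ if $p$ is odd and $m\geq2q+p+1$, or if $p$ is even and
$m\geq2q+p+2$.

If $m\geq2k$, this applies to all terms with $p+q=k$ and $q<k$. Hence
$E^2_{-1,k}=E^\infty_{-1,k}=0$, which is surjectivity. If $m\geq2k+2$, it
also applies for $p+q=k+1$ and $q<k$. Hence $E^2_{0,k}=E^\infty_{0,k}=0$,
which is injectivity.
\end{proof}

Omitting an additional object $s$ defines
$\Ga_n(f\sqcup\{s\})\to\Ga_n(f)$. Adjoining an arrow $t\colon y_1\to s$ with
$\varphi(t)=1$ defines a section $\nu$, whose image is the stabilizer of
$t$.

\begin{cor}\label{forget}
Both homomorphisms are $k$-isomorphisms if $n\geq2k+2\lambda+1$.
\end{cor}

\begin{proof}
Stabilize $\Ga_{n-1}(f\sqcup\{s\})$ by a handle $t\colon y_1\to s$ of value
$1$. The image fixes $t$, so this homomorphism factors through $\nu$. By
Theorem \ref{stability}, the section $\nu$ is onto on $H_i$ for $i\leq k$.
\end{proof}

We also need the case without base objects. Let $W$ be finite, and let
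$f_0\colon1\to W$. For $n\geq\max(2,2\ell(W))$, let $\bar\Ga_n(W)$ be the
quotient of $\Ga_n(f_0)\subset\Aut(F_n)$ by the conjugations with elements
of $\ker\varphi$.

\begin{cor}\label{closed}
$\Ga_n(f_0)\to\bar\Ga_n(W)$ is a $k$-isomorphism if $n\geq2k+2\ell(W)+2$.
\end{cor}

\begin{proof}
Identify the vertex groups of an admissible
$(f_0\sqcup\{1,\dots,p\})$-groupoid by arrows of value $1$. Its automorphism
group then becomes the $(p+1)$-fold fibre product of $\Ga_n(f_0)$ over
$\bar\Ga_n(W)$. The classifying spaces of these groups form the \v Cech
nerve of $B\Ga_n(f_0)\to B\bar\Ga_n(W)$, whose realization is
$B\bar\Ga_n(W)$. All face maps are $k$-isomorphisms by Corollary
\ref{forget}. So in the spectral sequence of the realization, for $q\leq k$,
we have $E^2_{0,q}=H_q(\Ga_n(f_0))$ and $E^2_{p,q}=0$ for $p>0$.
\end{proof}

\section{The $Q$-construction}

The plan of this section is as follows. We show that $\KK(\sQ_\sB)$ is a
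homology theory in $\sB$, and that $\KK(\sG_f)$ is its loop spectrum, for
every $\sY$. Theorem \ref{galatius} then identifies the coefficients of this
theory.

\subsection{D\'evissage}
Let $\sX^t\subset\sX$ be the full subcategory of trees. Let
$\sQ^t\subset\sQ$ be the full subcategory of graphs $\Theta$ such that
$\Theta\setminus\{*\}$ has no cycles.

\begin{lemma}\label{cofinal}
For every $\Theta$, the comma categories $\Theta\downarrow\sX^t$ and
$\Theta\downarrow\sQ^t$ are contractible. Hence the two inclusions do not
change homotopy colimits.
\end{lemma}

\begin{proof}
Each comma category is equivalent to a poset of pairs $(U,K)$. For $\sX^t$
the condition is that $U$ is a tree. The natural inequalities
$(U,K)\geq(U,\emptyset)\leq(*,\emptyset)$ contract this poset; here we list
only the edges of $K$.

For $\sQ^t$, the map $(U,K)\mapsto(U,K_0)\leq(U,K)$ is a deformation
retraction. Let $L$ be the lattice of connected subgraphs containing $*$.
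Call an interval $[a,b]$ of $L$ \emph{long} if $b$ contains a cycle disjoint
from $a$. The image of the retraction is the poset of the intervals
$[K_0,U]$ which are not long, ordered by reverse inclusion.

The poset of all intervals has a least element, so it is contractible. We
remove the long intervals one at a time, beginning with the largest. Any
interval containing a long one is long. So the link of $[a,b]$, when it is
removed, is the poset of its proper subintervals. This is the suspension of
the open interval $(a,b)$, and it suffices to show that $(a,b)$ is
contractible.

Let $a^+$ consist of $a$ and of the edges of $b$ which meet $a$. Since
$[a,b]$ is long, $a<a^+<b$. For $x\in(a,b)$, let $x'$ be the union of $a$
with the edges common to $x$ and $a^+$. Then $x'>a$, because $x$ is
connected. The inequalities $x\geq x'\leq a^+$ contract $(a,b)$.
\end{proof}

\begin{prop}\label{linear}
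1. There is an equivalence
$\KK(\sQ_\sB)\simeq|\sB|_+\wedge\KK(\sQ^t)$, natural in $\sB$. If $\sB$ is
connected, so is $|\sQ_\sB|$.

2. $\KK(\sX_f)$ is contractible. The monoid $\pi_0|\sX_f|$ is that of the
finite subsets of $\pi_0\sY$ under union, and the class of $\Theta$ is the
set of components of the objects $y_h$.
\end{prop}

\begin{proof}
Let $\sC$ be $\sQ^t$ or $\sX^t$. The finite set
$\gamma(\Theta)=\pi_0(\Theta\setminus\{*\})$ is contravariant in $\Theta$,
and it turns wedge sums into disjoint unions. For a space $Y$, consider the
$E_\infty$-monoid
\[
\sC[Y]:=\hocolim_{\Theta\in\sC}Y^{\gamma(\Theta)} .
\]
This functor of $Y$ preserves sifted homotopy colimits, because finite
powers do. For a finite set $Y$, the decomposition of a graph into wedge
summands gives $\sC[Y]\simeq|\sC|^Y$. So the assembly map from
$Y_+\wedge\KK(\sC)$ to the spectrum of $\sC[Y]$ is an equivalence for finite
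sets, and therefore for all spaces. Also
$\pi_0\sC[Y]=\pi_0\sC[\pi_0Y]$.

For $\Theta\in\sC$ the components of $\Pi(\Theta)$ are contractible. Hence
the groupoid of $\sB$-labels is naturally equivalent to
$\sB^{\gamma(\Theta)}$. If $\Theta$ is a tree, each component contains
exactly one half-edge at $*$, so the groupoid of $f$-labels is naturally
equivalent to $\sY^{\gamma(\Theta)}$. By Lemma \ref{cofinal},
\[
|\sQ_\sB|\simeq\sQ^t[\,|\sB|\,],\qquad|\sX_f|\simeq\sX^t[\,|\sY|\,].
\]

Let $T_s$ be the graph with one vertex, no edges and $s$ legs. Every object
of $\sQ^t$ maps to some $T_s$. The wedge of $T_s$ with a loop maps to $T_s$
and to $T_{s+2}$. The wedge of $T_s$ with an edge ending in a vertex with
two legs maps to $T_{s+1}$ and to $T_{s+2}$. So $|\sQ^t|$ is connected,
which proves 1.

In $\sX^t$ the unit $T_0$ is isolated. Among the other objects, those with
univalent base form a full subcategory with terminal object $T_1$. Its
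inclusion has a right adjoint, which inserts an edge at the base as in
Proposition \ref{spine}. Thus $|\sX^t|$ is equivalent to the monoid
$\{0,1\}$ with $1+1=1$, whose group completion is contractible. This proves
2.
\end{proof}

\subsection{The fibration}

\begin{theo}\label{plusQ}
Let $f\colon\sY\to\sB$ be equivalent to a functor as in Subsection
\ref{groupoids}. There is an equivalence
$\KK(\sG_f)\simeq\Omega\KK(\sQ_\sB)$, natural in $f$.
\end{theo}

\begin{proof}
Let $\sM_f$ be the category of pairs $(\Theta,\Delta)$, where
$\Theta\in\sX_f$ and $\Delta\ni*$ is a connected subgraph. Its morphisms are
the morphisms $(U,K)$ of $\sX_f$ such that $\Delta\subset U$ and $\Delta$ is
mapped into $\Delta'$. Forgetting $\Delta$ has the left adjoint
$\Theta\mapsto(\Theta,*)$, so $|\sM_f|\simeq|\sX_f|$. We have symmetric
monoidal functors
\[
\sG_f\longrightarrow\sM_f\stackrel{\pi}{\longrightarrow}\sQ_\sB,\qquad
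\Theta\mapsto(\Theta,\Theta),\qquad \pi(\Theta,\Delta)=\Theta/\Delta,
\]
whose composite is constant. As $\KK(\sM_f)$ is contractible, they define a
natural map $\KK(\sG_f)\to\Omega\KK(\sQ_\sB)$. To prove that it is an
equivalence, we may assume that $f$ is as in Subsection \ref{groupoids}.

\emph{Step 1: the fibres.}
Let $\Psi\in\sQ_\sB$, and let $S(\Psi)$ be the set of its half-edges at $*$.
The functor $(\Theta,\Delta)\mapsto\Theta|\Delta$ identifies the fibre of
$\pi$ over $\Psi$ with $\sG_f(S(\Psi))$. For the labels this is van Kampen's
theorem.

Let $u=(U,K)\colon\Psi\to\Psi'$, and let $(\Theta,\Delta)$ lie over $\Psi$.
Define $u_!(\Theta,\Delta)$ as follows: restrict $\Theta$ to the preimage of
$U$, enlarge $\Delta$ to the preimage of $K_0$, collapse the other
components of $K$, and transport the label. Every morphism out of
$(\Theta,\Delta)$ which lies over $u$ factors uniquely through
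$u_!(\Theta,\Delta)$, by a morphism in the fibre over $\Psi'$. Thus $\pi$ is
precofibred in the sense of \cite{Qu}. So the comma category
$\pi\downarrow\Psi$ is homotopy equivalent to the fibre, and the transition
maps correspond to the functors $u_!$.

On $\sG_f(S(\Psi))$, the functor $u_!$ attaches $K_0$ to the legs. We add
the edges of $K_0$ one at a time. Then, up to isomorphisms which change the
labels at the legs, $u_!$ is a composite of operations of two kinds:
\begin{itemize}
\item[(a)] two legs are joined to form an edge;
\item[(b)] a vertex with at least two new legs is attached at the end of a
leg.
\end{itemize}

\emph{Step 2: stabilization.}
Choose $R\in\sG_f$ with $*$ as its only vertex, such that $\FF(R)$ is
admissible of genus greater than $2\lambda$. The functor
$(\Theta,\Delta)\mapsto(\Theta\vee R,\Delta\vee R)$ lies over $\sQ_\sB$. A
subscript $\infty$ denotes the mapping telescope of this operation.

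After wedging with $R$, every object of $\sG_f(S)$ is admissible of genus
greater than $2\lambda$. By Lemma \ref{unique} and Proposition \ref{spine},
the components of $|\sG_f(S)|_\infty$ are indexed by $\ZZ$, through the
genus. Wedging with $R$ adjoins handles, so by Theorem \ref{stability} each
component has the stable homology of the groups $\Ga_n(f\sqcup S)$.

Both operations induce homology equivalences of these telescopes. Operation
(b), followed by omitting all new legs but one, is an isomorphism, so
Corollary \ref{forget} applies. Operation (a), preceded by the two sections
$\nu$ which create the legs, is the stabilization by a loop at $y_1$. So
Corollary \ref{forget} and Theorem \ref{stability} apply. Since
$\hocolim_\Psi|\pi\downarrow\Psi|\simeq|\sM_f|$, we conclude from (F2) that
the top map in the following square is a homology equivalence:
\[
\begin{array}{ccc}
|\sG_f|_\infty&\longrightarrow&
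\operatorname{hofib}\big(|\sM_f|_\infty\to|\sQ_\sB|\big)\\[2pt]
\downarrow&&\downarrow\\[2pt]
\sG_f^{gp}&\longrightarrow&
\operatorname{hofib}\big(\sM_f^{gp}\to|\sQ_\sB|\big).
\end{array}
\]
Here $|\sQ_\sB|$ is its own group completion, because it is connected. The
vertical maps are the telescopes of the group completion maps.

\emph{Step 3: group completion.}
In $\pi_0|\sG_f|$ every class is a summand of a multiple of $R$, by Lemma
\ref{unique}. The same holds in $\pi_0|\sM_f|$, by Proposition \ref{linear}.
By (F1), the left map is a homology equivalence, and $|\sM_f|_\infty$ has
the homology of the contractible space $\sM_f^{gp}$. The homotopy fibres of
the right map are equivalent to $|\sM_f|_\infty$, so this map is a homology
equivalence too.

Hence the bottom map is a homology equivalence of infinite loop spaces, and
therefore an equivalence. Both spectra in the statement are connective, so
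the theorem follows.
\end{proof}

\subsection{Proof of Theorem \ref{technical}}
By Theorem \ref{plusQ}, the map $\KK(\sG_f)\to\KK(\sG_{\mathrm{id}_W})$ is
an equivalence. By (F1) and Theorem \ref{stability}, the spaces $B\Ga_n(f)$
and $B\Ga_{n+r-1}(\mathrm{id}_W)$ map by $k$-isomorphisms to components of
the two group completions. This proves the assertion about the first
homomorphism.

Let $\sB$ be a connected groupoid. Sending an object $b$ to an oriented loop
with constant label $b$ defines a functor
$\sB\to\sG_{\mathrm{id}_\sB}$, and so a natural map
\begin{equation}\label{unit}
\Sigma^\infty|\sB|_+\longrightarrow\KK(\sG_{\mathrm{id}_\sB})
\simeq|\sB|_+\wedge\Omega\KK(\sQ^t).
\end{equation}
The equivalence is given by Theorem \ref{plusQ} and Proposition
\ref{linear}. For $\sB=W$, the source is the spectrum of the free symmetric
monoidal groupoid $\coprod_nW\wr\Sigma_n$, by the
Barratt--Priddy--Quillen--Segal theorem \cite{Se}. The map \eqref{unit} is
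then induced by the inclusions $W\wr\Sigma_n\subset\Ga_n(\mathrm{id}_W)$.

If $\sB$ is contractible, \eqref{unit} is an equivalence by Theorem
\ref{galatius}. Apply this to the contractible groupoid with set of objects
$W$, on which $W$ acts freely with quotient the one-object groupoid $W$.
Both sides of \eqref{unit} commute with homotopy orbits. So \eqref{unit} is
an equivalence for $\sB=W$, and by (F1) the inclusions induce an isomorphism
in homology in the limit.

Finally, $W\wr\Sigma_n\to W\wr\Sigma_{n+1}$ is a $k$-isomorphism for
$n\geq2k+2$ and every group $W$ \cite[Proposition 1.6]{HW}. The same holds
for $\Ga_n(\mathrm{id}_W)$, by Theorem \ref{stability}. This proves the
remaining assertions. \qed

\section{Main theorem for permutation actions}

\begin{proof}[Proof of Theorem \ref{perm}]
Consider first a group $W$ acting on $P$, and a free $W$-set $S$ with $n$
orbits. Then $(P*F(S))\rtimes W=(P\rtimes W)*F_n$. This identifies
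$\Aut_W(P;S)$ with $\Ga_n(f)$, where $f\colon P\rtimes W\to W$ is the
projection. Here $r=1$ and $\lambda=0$. By Theorem \ref{technical}, both
$\Ga_n(f)\to\Ga_n(\mathrm{id}_W)$ and its restriction to
$\Aut_W(S)=W\wr\Sigma_n$ are $k$-isomorphisms for $n\geq2k+2$. So the
theorem holds for free actions.

In general we use induction on the number of orbit types. Let $H$ be a
stabilizer of least order, and write $S=S'\sqcup S''$, where $S''$ is the
union of the orbits of type $G/H$. By the uniqueness of reduced words,
\begin{equation}\label{fixed}
(P*F(S))^J=P^J*F(S^J)\qquad\text{for every }J\leq G .
\end{equation}
If $J$ is the stabilizer of a point of $S'$, then $S^J\subset S'$. Hence
$\Aut_G(P;S)$ preserves $P':=P*F(S')$, and we obtain a split extension
\[
1\to\Aut_G(P';S'')\to\Aut_G(P;S)\to\Aut_G(P;S')\to1 .
\]

Let $W=N_G(H)/H$, which acts freely on $(S'')^H$. An equivariant
endomorphism of $P'*F(S'')$ fixing $P'$ is given by one $H$-fixed element
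for each orbit of $S''$. By \eqref{fixed}, restriction to the $H$-fixed
subgroup is therefore an isomorphism
$\Aut_G(P';S'')\cong\Aut_W((P')^H;(S'')^H)$. By the free case,
$\Aut_G(S'')\subset\Aut_G(P';S'')$ is a $k$-isomorphism.

Now consider the inclusions
\[
\Aut_G(S)=\Aut_G(S'')\times\Aut_G(S')\subset
\Aut_G(S'')\times\Aut_G(P;S')\subset\Aut_G(P;S).
\]
The first is a $k$-isomorphism by induction and the K\"unneth formula, and
the second by (F3).
\end{proof}

Bohmann and Szymik \cite{BS} define assembly maps for the algebraic
$K$-theory of Lawvere theories. For the theories of groups and of $G$-sets,
theirs is a map
\[
\KK(\mathrm{Groups})\wedge BG_+\longrightarrow
\KK(G\text{-}\mathrm{Groups}),
\]
where the two spectra are those of the groupoids of finitely generated free
objects.

\begin{cor}\label{assembly}
This map is an equivalence for every group $G$.
\end{cor}

\begin{proof}
The assembly maps are natural in the theories. By Theorem \ref{galatius},
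the map is thus identified with
$\KK(G\text{-}\mathrm{Sets})\to\KK(G\text{-}\mathrm{Groups})$. This is
\eqref{unit} for $\sB=G$.
\end{proof}

\section{The Main Theorem: general case}

We first translate Theorem \ref{technical} into the language of strata. For
a stratum $c$, with data $(C,Z,W)$, let $\mathrm{Eq}_c$ be the space of
$W$-maps $C\to C$ which are homotopy equivalences and are the identity on
$Z$.

\begin{lemma}\label{layer}
Under the hypothesis of Theorem \ref{main}, the following hold.

1. The components of $\mathrm{Eq}_c$ are contractible. If $c$ is trivial,
then $\pi_0\mathrm{Eq}_c=1$. Otherwise $\pi_0\mathrm{Eq}_c$ is
$\bar\Ga_{n_c}(W)$ if $Z=\emptyset$, and $\Ga_{n_c}(f_c)$ if
$Z\neq\emptyset$, for a functor $f_c$ with $\lambda\leq\ell(W)$.

2. Every $W$-homotopy equivalence $\alpha$ of $Z$ which preserves its
components extends to a $W$-map $C\to C$ which is a homotopy equivalence.
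\end{lemma}

\begin{proof}
The graph $C$ is obtained from $Z$ by attaching free $W$-cells. If $c$ is
trivial, the space of extensions of any $W$-map $Z\to C$ is therefore
contractible, and both assertions follow.

Let $c$ be nontrivial and $Z\neq\emptyset$. Let $\sY$ and $\FF$ be the
fundamental groupoids of the Borel constructions $Z_{hW}$ and $C_{hW}$, with
one base point in each of the $r$ components of $Z_{hW}$. The projection to
$BW$ gives $f_c\colon\sY\to W$ and $\varphi\colon\FF\to W$. By van Kampen's
theorem, $\FF$ is a free $f_c$-groupoid on
$\chi(Z/W)-\chi(C/W)=n_c+r-1$ arrows. It is admissible, since $C$ is
connected.

As the cells outside $Z$ are free, the $W$-maps $C\to C$ with given
restriction to $Z$ correspond to the maps $C_{hW}\to C_{hW}$ over $BW$ with
given restriction to $Z_{hW}$. All these spaces are aspherical, and $Z$ is
nonempty. So the space of extensions is homotopy discrete, and its
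components are the functors $\FF\to\FF$ over $W$ with given restriction to
$\sY$. This proves 1. For 2, note that $\alpha$ induces an automorphism of
$\sY$ over $W$. Twisting the inclusion $\sY\subset\FF$ by it gives a second
admissible $f_c$-groupoid of genus $n_c$. By Lemma \ref{unique} the two are
isomorphic, and an isomorphism gives the extension.

If $Z=\emptyset$, then 2 is trivial. Apply the same argument to one orbit in
$C$: the equivalences fixing a point form a homotopy discrete space with
group of components $\Ga_{n_c}(f_0)$. This space is the fibre of the
evaluation map $\mathrm{Eq}_c\to C$. The boundary homomorphism sends
$\pi_1(C)=\ker\varphi$ to the corresponding conjugations, and it is
injective because $n_c\geq2$. This proves 1.
\end{proof}

For each nontrivial stratum we define a group $T_c$, and a homomorphism
$\rho_c$ to $T_c$ from the group of $W$-homotopy equivalences of the pair
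$(C,Z)$. If $Z=\emptyset$, let $T_c=\bar\Ga_{n_c}(W)$, and let $\rho_c$ be
the identification of Lemma \ref{layer}. If $Z\neq\emptyset$, collapse $Z$
to a point, and let $\rho_c$ be the action on
\[
\pi_1\big((C/Z)_{hW}\big)=W*F_{n_c+r-1},\qquad\text{so that}\quad
T_c=\Ga_{n_c+r-1}(\mathrm{id}_W).
\]
In this case the restriction of $\rho_c$ to $\pi_0\mathrm{Eq}_c$ is the
first homomorphism of Theorem \ref{technical}. By that theorem and Corollary
\ref{closed}, in both cases
\begin{itemize}
\item[(i)] $\rho_c\colon\pi_0\mathrm{Eq}_c\to T_c$ is a $k$-isomorphism;
\item[(ii)] $H_i(T_c)\cong H_i(Q_0((BW_c)_+))$ for $i\leq k$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main}]
List the conjugacy classes of subgroups $(H_1),(H_2),\dots$ by decreasing
order. Let $X_j\subset X$ be the subgraph of points whose stabilizer lies in
one of the first $j$ classes. Every $G$-map and every $G$-homotopy preserves
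$X_j$. Let $\mathrm{Eq}(X_j)$ be the space of $G$-homotopy equivalences of
$X_j$ which preserve the components of $X^{H_1},\dots,X^{H_j}$, and put
$E_j=\pi_0\mathrm{Eq}(X_j)$. Then $E_0=1$, and the last of these groups is
$\sE^0_G(X)$.

The graph $X_j$ is obtained from $X_{j-1}$ by attaching cells of type
$G/H_j$. So an extension of a $G$-map over $X_j$ is the same as an
$N_G(H_j)$-equivariant extension over $X^{H_j}$. Moreover, a $G$-map
$X_j\to X_j$ is a $G$-homotopy equivalence if it is a homotopy equivalence
on the fixed sets of all isotropy groups \cite[II.2]{tD}. Hence the
restriction map $\mathrm{Eq}(X_j)\to\mathrm{Eq}(X_{j-1})$ is a fibration
with fibre $\prod_c\mathrm{Eq}_c$, where $c$ runs over the strata belonging
to $H_j$. It is surjective by Lemma \ref{layer}, 2.

By Lemma \ref{layer}, 1, and induction, all the spaces $\mathrm{Eq}(X_j)$
are homotopy discrete. Thus we have extensions
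\[
1\to\prod_c\pi_0\mathrm{Eq}_c\to E_j\to E_{j-1}\to1 ,
\]
where only the nontrivial strata contribute. The homomorphisms $\rho_c$ are
defined on all of $E_j$. By (i) and (F3), the homomorphism
$E_j\to E_{j-1}\times\prod_cT_c$ is a $k$-isomorphism. By induction on $j$,
so is
\[
\sE^0_G(X)\longrightarrow\prod_{c\ \mathrm{nontrivial}}T_c .
\]
The integral statement now follows from (ii) and the K\"unneth formula.

For finite $W$ the space $Q_0(BW_+)$ is rationally acyclic. Since
$\sE^0_G(X)$ has finite index in $\sE_G(X)$, the rational statement follows
by transfer.
\end{proof}

\begin{rem}\label{centralizer}
Let $X$ realize $G\subset\Out(F_n)$, $n\geq2$, and let $\tilde G$ be the
preimage of $G$ in $\Aut(F_n)$. The universal cover of $X$ is a tree on
which $\tilde G$ acts with finite stabilizers, so it is a classifying space
for proper actions of $\tilde G$. Hence $\sE_G(X)$ is the group of
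automorphisms of $\tilde G$ over $G$, modulo conjugation by $F_n$. Such an
automorphism is the conjugation by its restriction to $F_n$, and the
restrictions which occur are those whose outer class commutes with $G$.
Therefore $\sE_G(X)$ is the centralizer of $G$ in $\Out(F_n)$.
\end{rem}

\end{document}
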